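\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\lo}{\mathit{lo}}
\newcommand{\hi}{\mathit{hi}}

\title{Nearly Optimal Deterministic Searching\\ in Dynamic Ordered Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We maintain a set of $n$ integers below $U$ under insertions, deletions and
predecessor searches, deterministically and in linear space, in worst-case time
\[
O\left(\frac{\log\log U}{\log(\log\log U/\log\log n)}
+\log\log n\cdot\log\log\log n\right)
\]
per operation. The best previous deterministic bound of this kind was the
$O(\log\log n\cdot\frac{\log\log U}{\log\log\log U})$ that Andersson and Thorup
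obtained with exponential search trees.

For universes of polynomial size, the time drops from
$O((\log\log n)^2/\log\log\log n)$ to $O(\log\log n\cdot\log\log\log n)$. This is
new even for membership queries, and even with amortization.

A refined bound, which takes the word length into account, is optimal also among
randomized structures unless the keys are short. For short keys a gap of at most
a factor $O(\log\log\log n)$ remains.
\end{abstract}

\section{Introduction}

\subsection{The problem}
We want to store a set $S$ of $n$ distinct keys from $\{0,\ldots,U-1\}$, where
$U=2^\ell$, subject to the following operations.
\begin{description}
\item[Insert$(x)$] Add $x$ to $S$.
\item[Delete$(x)$] Remove $x$ from $S$.
\item[Search$(x)$] Return the largest key of $S$ that is at most $x$, if there is one.
\end{description}
A \emph{look-up} only asks whether $x$ itself is stored. A structure for look-ups
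is a \emph{dictionary}.

If hashing is allowed, the optimal time in linear space is known for all values of
the parameters. The best deterministic bounds have been larger by a factor of up
to $\log\log n$. \emph{We show that the optimal randomized bound can be achieved
deterministically and in the worst case, apart from an additive term
$O(\log\log n\cdot\log\log\log n)$.}

\subsection{History}
Van Emde Boas \cite{vEB77} supported all three operations in $O(\log\log U)$ time
and $O(U)$ space. Hashing reduces the space to $O(n)$ \cite{Wil83,MN90}, but makes
the structure randomized. The fusion trees of Fredman and Willard \cite{FW93} gave
the first deterministic sublogarithmic bound in linear space.

Andersson and Thorup \cite{And96,AT07} introduced exponential search trees. With
the static structure of Beame and Fich \cite{BF02}, and with word length $W$, they
obtained the deterministic worst-case bound
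\begin{equation}\label{eq:AT}
O\left(\min\left\{\sqrt{\frac{\log n}{\log\log n}},\ \
\log\log n\cdot\frac{\log\log U}{\log\log\log U},\ \
\log\log n+\frac{\log n}{\log W}\right\}\right).
\end{equation}
The first term is optimal as a function of $n$ alone. They expected that the other
two could be improved.

P\u{a}tra\c{s}cu and Thorup \cite{PT14} improved the third term to
$O(1+\log n/\log W)$. Building on \cite{PT06}, they also determined the optimal
randomized bound, which we quote as Theorem~\ref{thm:PT}.

The second term has resisted improvement even for dictionaries. Deterministic
dictionaries with constant look-up time and $n^\varepsilon$ update time are known
\cite{HMP01}, and so are dictionaries with $(\log\log n)^{O(1)}$ look-up time and
polylogarithmic update time \cite{Pag00}. Very recently, Yingchareonthawornchai and
Zuzic \cite{YZ26} proved that a deterministic linear space dictionary with $U=n^2$
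needs $\Omega(\log\log\log n)$ amortized time per operation. They list the
$O((\log\log n)^2/\log\log\log n)$ bound from (\ref{eq:AT}) as the best known upper
bound for that problem.

\subsection{Model of computation}
We use the word RAM with word length $W\ge\ell$ and the standard instructions:
comparison, addition, subtraction, multiplication, shifts and bitwise Boolean
operations. As for fusion trees, a few constants depending only on $W$ are
available. Division by a number known in advance takes constant time using a
precomputed reciprocal. Space is measured by the largest address used. We assume
that $W$ exceeds a large constant.

All our algorithms are deterministic, and all our bounds are worst-case. We write
$\log x$ for $\max\{1,\log_2x\}$.

\subsection{Techniques and main theorems}
The bounds are expressed in the two parameters
\[
b=\log\frac{\ell}{\log W}\le\log\log U
\qquad\text{and}\qquad
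r=\log\frac{\log n}{\log W}\le\log\log n .
\]
We first reduce the problem to one without deletions, in which factors polynomial
in $W$ may be wasted in both space and insertion time.

\begin{theorem}\label{thm:reduction}
Suppose that for every capacity $N$ there is a structure that uses $NW^{O(1)}$
space and set-up time, accepts $N$ insertions in $W^{O(1)}$ time each, and searches
in time $Q(N)$, where $Q$ is non-decreasing. Then there is a linear space structure
supporting insert, delete and search in time $O(Q(n)+r)$.
\end{theorem}

This reduction uses familiar methods. The main work lies in the next theorem.

\begin{theorem}\label{thm:incremental}
The hypothesis of Theorem~\ref{thm:reduction} holds with
$Q(n)=O\bigl(b/\log(b/r)+r\log r\bigr)$.
\end{theorem}

Combining the two theorems, and using the fusion trees of \cite{PT14} when they are
faster, we get our main result.

\begin{corollary}\label{cor:main}
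There is a deterministic linear space structure supporting insert, delete and
search in worst-case time
\[
O\left(\min\left\{1+\frac{\log n}{\log W},\ \ \frac{b}{\log(b/r)}+r\log r\right\}\right).
\]
In particular, the time is $O(\log\log U+\log\log n\cdot\log\log\log n)$. For keys
of $(\log n)^{O(1)}$ bits it is $O(\log\log n\cdot\log\log\log n)$.
\end{corollary}

Up to constant factors, $b/\log(b/r)$ is increasing in both $b$ and $r$, so the
bound in the abstract follows. Corollary~\ref{cor:main} also implies all of
(\ref{eq:AT}). It should be compared with the following result.

\begin{theorem}[P\u{a}tra\c{s}cu and Thorup \cite{PT14}]\label{thm:PT}
For $n\le U/2$, with randomization allowed, the optimal expected time of the slowest
operation is $\Theta(\min\{1+\log n/\log W,\ b/\log(b/r)\})$.
\end{theorem}

Thus Corollary~\ref{cor:main} is optimal whenever $b\ge r\log r\log\log r$. For
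smaller $b$ it is within a factor $O(\log r)$ of optimal. We have not been able to
remove this factor, so the van Emde Boas bound $O(\log\log U)$ remains open for
short keys.

Several ingredients come from earlier work. Binary search over the prefixes of a key
is from \cite{vEB77,Wil83}. Slowly rebuilt dictionaries of heavy trie nodes appear
in the string searching of \cite{AT07}. Section~\ref{sec:signatures} follows the
plan of Pagh \cite{Pag00}: apply the logarithmic method \cite{BS80,Ove83},
concatenate the hash functions of its layers, and search on the concatenation.
Section~\ref{sec:multiway} uses the parallel hashing of \cite{BF02,PT06}. Our search
backtracks over unreliable answers, as in binary search with errors
\cite{RMK80,FRPU94}. What we believe to be new is the use of tests of graded
strength to share one binary search among all levels, and the way we find address
space for these tests.

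\subsection{Contents}
Section~\ref{sec:ideas} outlines the construction, and Section~\ref{sec:tools}
collects tools. Section~\ref{sec:signatures} reduces dictionaries to a problem that
we call path search. Section~\ref{sec:path} solves path search, which already gives
the search time for short keys. Section~\ref{sec:long} handles long keys and proves
Theorem~\ref{thm:incremental}. Section~\ref{sec:reduction} proves
Theorem~\ref{thm:reduction}, and Section~\ref{sec:open} states an open problem.

\section{The main ideas}\label{sec:ideas}
This section is informal, and the proofs do not depend on it.

Store the keys in a trie of depth $2^b$. A search must find the deepest node on the
path of the query key. Given a constant time dictionary of all nodes, binary search
would do this in $b$ steps. Deterministically, we can afford such a dictionary only
for heavy nodes. If a node has $m$ keys below it, then its descendants with more than
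$\sqrt m$ keys are few and change slowly, so we can keep rebuilding a static
dictionary for them. Say that we go down one \emph{level} when the number of keys
drops to its square root. One binary search takes us down one level, and there are
$r$ levels. The resulting bound $O(br)$ is essentially that of an exponential search
tree.

When a look-up among the heavy nodes fails, the node may be absent or merely light.
We proceed as if it were absent, and check this assumption from time to time. Suppose
that we have a test of \emph{strength} $\rho$, which finds nodes up to $\rho$ levels
down in $O(\rho)$ time. For each power of two $\rho$, we run it once every
$\rho\log r$ steps. This costs constant time per step. A wrong assumption about a node
$\rho$ levels down is corrected within $O(\rho\log r)$ steps, and we have then
descended $\rho$ levels. The total time is $O(b+r\log r)$.

We can build a test of strength $\rho$, but it needs a sparse table of about
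$m^{2^\rho}$ words. Most nodes cannot have that much space. However, the nodes that
were heavy some time ago can be placed in a global static dictionary, and the nodes
that have grown since then are few, so they can be given large tables. A first phase
of the search balances these two cases and reaches a node whose space is polynomial
in its weight. As we descend from there the weight shrinks, while the space per node
stays the same. Hence stronger and stronger tests become available.

\section{Basic tools}\label{sec:tools}
A \emph{name} is an integer of $O(W)$ bits. Our dictionaries store names, each with
a pointer. All capacities are $2^{O(W)}$. Until Section~\ref{sec:reduction} an
address may occupy a constant number of words, and every dynamic structure is set up
in $W^{O(1)}$ time.

A memory region of any size can be reserved, or reset to zero, in constant time. This
is the lazy initialization of \cite[Exercise 2.12]{AHU74}, which costs a constant
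factor in time and space. We nest such regions only to constant depth.

We often perform a slow insertion \emph{in the background}, a little at a time. To
keep answering queries meanwhile, we maintain two copies of the structure. We update
the first while the second answers queries, and then exchange their roles.

We use the following known results.
\begin{description}
\item[(K1)] The most significant bit of a word can be found in constant time. A static
fusion node searches $W^{1/6}$ keys in constant time and is built in $W^{O(1)}$ time
\cite{FW93}. Hence a B-tree of such nodes searches $m$ keys in $O(1+\log m/\log W)$
time, with insertions in $W^{O(1)}$ time. A dynamic fusion tree supports insert, delete
and search in $O(1+\log m/\log W)$ time and linear space \cite{PT14}.
\item[(K2)] For $m$ keys of $O(\log m)$ bits, a static dictionary with constant look-up
time and $O(m)$ space can be built in $O(m\log m)$ time \cite{HMP01}.
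\item[(K3)] Given $m$ distinct integers of $f=O(W)$ bits, let $s=2\log m+O(1)$ with a
suitable constant. If $s<f$, then in $(mW)^{O(1)}$ time we can find $\alpha<2^f$ such
that the top $s$ bits of $\alpha y\bmod 2^f$ are distinct for the given integers $y$
\cite{Ram96}.
\item[(K4)] The items of a list growing to at most $m$ items can be given increasing
labels from a range of size $O(m)$, with $O(\log^2m)$ time and label changes per
insertion \cite{Wil92}.
\item[(K5)] A van Emde Boas tree over a universe of size $m$ uses $O(m)$ space
\cite{vEB77}. If its recursion stops at bit vectors of one word, each operation takes
$O(\log(\log m/\log W))$ time.
\end{description}

The next lemma combines reduction modulo a prime \cite{FKS84} with a greedy choice of
small primes, as in \cite{CL15}.

\begin{lemma}\label{lem:moduli}
Let $\beta\ge W^3$ and $k\le W$, and let $X$ be a nonempty set of at most $\beta^k$
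names. In $|X|\beta^{O(1)}$ time we can find $4k$ positive integers, each at most
$\beta$, such that the names in $X$ are distinct modulo their product.
\end{lemma}
\begin{proof}
The difference of two names has $O(W)$ prime divisors, and there are
$\Omega(\beta/\log\beta)$ primes up to $\beta$. So two names agree modulo at most a
fraction $\beta^{-1/2}$ of these primes.

Consider the pairs that agree modulo all the numbers chosen so far. By averaging, some
prime leaves at most a fraction $\beta^{-1/2}$ of them in agreement. We find such a
prime by trying them all and counting pairs by sorting. We start with fewer than
$\beta^{2k}$ pairs, so none is left after $4k$ choices.
\end{proof}

\begin{lemma}\label{lem:static}
A static dictionary with constant look-up time for a nonempty set $X$ of names can be
built in $|X|W^{O(1)}$ time and space.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:moduli} with $\beta=W^3$ and the least possible $k\geq 1$. The
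residues are distinct and less than $(|X|W^3)^4$. Pad them with dummy keys to
$|X|W^3$ keys and apply (K2). Store each name with its residue, so that a look-up can
verify it.
\end{proof}

Finally we need a variant of a well-known game with counters \cite{DS87,LO88,AT07}.

\begin{lemma}\label{lem:counters}
Consider non-negative counters, initially zero, which change in rounds. At the start of
a round, if some counter exceeds $4q$, then a largest counter is decreased by at least
$3q$, and one new counter of value at most $3q$ may be created. Next the counters are
increased by at most $q$ in total. Further decreases are allowed at any time. Then no
counter exceeds $O(q\log t)$ in the first $t$ rounds.
\end{lemma}
\begin{proof}
Let $\Phi$ be the sum of $(3/2)^{z/q}-1$ over all counter values $z$. Let $M$ be the
largest value of $(3/2)^{z/q}$ at the start of a round. Since
$(3/2)^\theta-1\le\theta/2$ for $0\le\theta\le1$, the increases add at most $M/2$ to
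$\Phi$.

If some counter exceeds $4q$, the decrease removes at least $(1-(2/3)^3)M>M/2$, and the
new counter adds less than $3$. Otherwise $M/2<3$. So $\Phi\le3t$ after $t$ rounds, and
the bound follows.
\end{proof}

\section{From dictionaries to path search}\label{sec:signatures}
We need to search both the trie of the keys and certain tries of hash values. The
following problem covers both.

\begin{definition}
A \emph{named tree} is a rooted tree of depth at most $d\le W^3$ whose nodes have
distinct names. It grows by insertions of paths that start at the root and are given by
the names of their nodes.

A \emph{query} is a sequence of names $x_0,\ldots,x_d$, any one of which can be computed
in constant time. For some $i^*$, the names $x_0,\ldots,x_{i^*}$ form a path from the
root, and no later $x_i$ names a node. \emph{Path search} returns the node $x_{i^*}$.
\end{definition}

\begin{lemma}\label{lem:signatures}
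Let $\beta\ge W^5$ be a power of two, let $2\le k\le W$, and let
$N\le\beta^k\le2^{O(W)}$. A dictionary for $N$ insertions of distinct names reduces to a
named tree of depth at most $4k^2$ and degree at most $\beta^3$. The tree receives at
most $\beta^2N$ paths, and its node names are less than $\beta^{O(k^2)}$.

A look-up takes one path search and constant further time. An insertion takes
$\beta^{O(1)}$ path insertions and $\beta^{O(1)}$ further time and space.
\end{lemma}
\begin{proof}
\emph{Layers.} For $1\le j<k$ let $s_j=\beta^{k-j}$. After $t$ insertions, put
\[
t_0=0,\qquad t_j=\max\{0,(\lfloor t/s_j\rfloor-1)s_j\}.
\]
Then $t_0\le t_1\le\cdots\le t_{k-1}$. \emph{Layer $j$} consists of the names with
insertion numbers $t_{j-1}+1,\ldots,t_j$, and there are at most $2\beta s_j$ of them.
Fewer than $2\beta$ names come after layer $k-1$. We keep these in a static dictionary
that is rebuilt at every insertion.

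While $\lfloor t/s_j\rfloor=i$, layer $j$ does not change. We call it \emph{version}
$(j,i)$ and say that this version is \emph{current}. Throughout this period the current
versions of layers $1,\ldots,j-1$ are fixed too. We call them the \emph{elders} of
$(j,i)$.

\emph{Paths.} Each version gets $4k$ factors from Lemma~\ref{lem:moduli}, separating its
names. The versions with $i\le1$ are empty, and their factors are all $1$. For a version
$(j,i)$, list the factors of its elders in order, followed by its own, as
$p_1,\ldots,p_{4kj}$. Put $M_e=p_1\cdots p_e$. The \emph{path of a name $y$} in this
version consists of the root and the nodes named
\[
(e,\ i_e,\ y\bmod M_e),\qquad e=1,\ldots,4kj,
\]
where $i_e$ is the number of the version that supplied $p_e$. The version stores these
moduli, so each node name is computed in constant time. A modulus larger than all names
is not stored, since it leaves $y$ unchanged.

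A node name determines the one before it, so the paths form a tree. A child of a node is
specified by one of at most $\beta$ residues and one of at most $\beta+2$ versions. This
gives the bounds on depth, degree and node names.

To \emph{build} a version, we compute its factors and insert the paths of its names. We
say that $y$ \emph{owns} the last node of its path. Different names of the version own
different nodes. Every node stores a static dictionary of the at most $k$ names that own
it or one of its ancestors.

\emph{Schedule.} For $i\ge2$, the names of version $(j,i)$ are known after $(i-1)s_j$
insertions. We build it during the next $s_j/2$ insertions, which takes $\beta^{O(1)}$
time and path insertions for each of them. A nonempty elder $(j',i')$ has
$i's_{j'}\le is_j$, so it is complete after
\[
(i'-\tfrac12)s_{j'}\le is_j-s_{j'}/2\le(i-1)s_j
\]
insertions. Thus the elders of a version are complete before its construction begins. It
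follows that an owned node is created by its owner. Hence the dictionary of owners at a
node can be built when the node is created, and it never changes. Nothing is ever
removed from the tree, and the total number of paths is at most
$2\beta kN\le\beta^2N$.

\emph{Look-up.} To look up $y$, first try the dictionary of the latest names. Then perform
a path search, using as query the path of $y$ in the current version of layer $k-1$.
Consult the dictionary of owners at the node returned. If $y$ belongs to a layer, then
the node it owns in the current version of that layer lies on the query path. So $y$ is
found.
\end{proof}

\begin{corollary}[fast dictionary]\label{cor:fast}
With $\beta,k,N$ as in Lemma~\ref{lem:signatures}, there is a dictionary with look-up time
$O(\log k)$, insertion time $\beta^{O(1)}$ and space $\beta^{O(k^2)}$.
\end{corollary}
\begin{proof}
Keep the nodes in a table indexed directly by their names, and do path search by binary
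search on the depth.
\end{proof}

\section{Path search}\label{sec:path}
Consider a named tree that receives at most $N$ paths. Let $u\ge W^5$ be a power of two
that bounds the number of children of a node. Put $n_i=u^{2^i}$. In this section
$b=\log d$, and $r$ is the least integer $r\ge0$ with $n_r\ge N$. We prove the following.

\begin{proposition}\label{prop:path}
Path search can be supported in $O((b+r)\log r)$ time, with $u^{O(1)}$ time per path
insertion and $Nu^{O(1)}$ space.
\end{proposition}

The \emph{weight} $|v|$ of a node is the number of inserted paths through it. Its
\emph{level} $\lev(v)$ is the least $i\ge0$ with $|v|\le n_i$. A node counts as its own
descendant.

Each node stores its weight, its level, an array of its ancestors, and a list of the paths
through it in order of insertion. It also stores a static dictionary of its children. A
node of level $0$ stores a static dictionary of all its descendants. These dictionaries
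are rebuilt whenever they change. All of this takes $u^{O(1)}$ time and space per
insertion. From a node of level $0$, binary search finishes a query in $O(b)$ time. So we
assume $r\ge1$.

\subsection{Selecting heavy nodes}

\begin{lemma}\label{lem:select}
Let $v$ be a node and $\tau\ge1$ an integer. After every $\tau$ insertions through $v$ we
can \emph{select} at most one new descendant of $v$, so that at all times every unselected
descendant has weight at most $u\tau/4$. This takes $u^{O(1)}$ time and space per
insertion through $v$.
\end{lemma}
\begin{proof}
Select a heaviest unselected descendant, using a balanced search tree to find it. Give
each descendant a counter that equals its weight until it is selected, and is zero
afterwards. In $\tau$ insertions the counters increase by at most $q=(d+1)\tau$ in total.
By Lemma~\ref{lem:counters} they stay below $O(d\tau\log N)=O(W^4\tau)$, which is at most
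$u\tau/4$.
\end{proof}

In particular, a descendant of weight at least $u\tau$ was selected at least $\tau$
insertions ago. So after each selection we have $\tau$ insertions through $v$ in which to
record it in the background.

\subsection{Old nodes and new nodes}\label{sec:generations}
Fix $j$ with $0\le j<r$, and put $T_j=\lceil N/n_j\rceil$. Since $n_j<N$, we have
$T_jn_j\le2N$. We run Lemma~\ref{lem:select} at the root with $\tau=n_j/u$, which selects
at most $uT_j$ nodes.

Every $T_j$ insertions we start a new \emph{generation}. It has two parts.
\begin{itemize}
\item A static dictionary $G_j$ of the nodes selected before the generation started. It is
built during the first $T_j$ insertions of the generation.
\item A named tree $Y_j$, initially empty, which receives copies of some of the paths.
Every newly inserted path is copied to $Y_j$. In addition, if the new path is the $s$th
one through a node $v$ since the generation started, then the $s$th path in the list of
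$v$ is copied to $Y_j$, unless it is already there.
\end{itemize}
A generation lives for $2T_j$ insertions and is in service during the second half of its
life. The first generation is in service from the beginning. From now on, $G_j$ and $Y_j$
refer to the generation in service when a query is discussed.

Two generations are alive at a time, and they reuse two memory regions. Each insertion
causes at most $d+2$ insertions into each live $Y_j$. Hence $Y_j$ has $O(T_jd^2)$ nodes.
\emph{We can therefore reserve $n_ju^{O(1)}$ words for every node of $Y_j$, within a total
of $Nu^{O(1)}$.}

A node is \emph{$j$-covered} if all paths through it have been copied to $Y_j$. Its
descendants are then $j$-covered too. Nodes and their copies point to each other, with
the pointers stamped by generation. So we can check in constant time whether a node is
$j$-covered, by comparing its weight with that of its copy.

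\begin{lemma}\label{lem:three}
For each $j<r$, every node is in $G_j$, or has level at most $j$, or is $j$-covered.
\end{lemma}
\begin{proof}
If $v$ is not in $G_j$, then it had at most $n_j/4$ paths when the generation started. If
also $|v|>n_j$, then it has more new paths than old ones. By the copying rule, all of
them are in $Y_j$.
\end{proof}

\subsection{Local dictionaries}
In this subsection, weights and levels are measured in $Y_j$. Put $J=\lceil\log r\rceil$.
Let $v$ be a node of $Y_j$, let $1\le\lambda\le j+1$, and let
$\rho\in\{0,1,2,4,\ldots,2^J\}$. A \emph{local dictionary} $D(v,\lambda,\rho)$ stores
descendants of $v$. As long as $|v|\le n_\lambda$, it must contain all those of level at
least $\max\{1,\lambda-\rho\}$. When $|v|$ exceeds $n_\lambda$, it is abandoned.

\begin{lemma}\label{lem:local}
There is a constant $c$ such that, if $\rho=0$ or $\rho\le j-c-\lambda$, we can maintain
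$D(v,\lambda,\rho)$ with look-up time $O(1+\rho)$. It takes $u^{O(1)}$ time and space per
insertion through $v$, and a reserved region of $n_ju^{O(1)}$ words.
\end{lemma}
\begin{proof}
Put $\mu=\max\{0,\lambda-\rho-1\}$, and run Lemma~\ref{lem:select} at $v$ with
$\tau=n_\mu/u$. The required nodes have weight above $n_\mu=u\tau$. So it suffices to add
each selected node to a dictionary in $\tau u^{O(1)}$ time, in the background. At most
$n_\lambda/\tau$ nodes are selected.

If $\rho=0$, then $n_\lambda/\tau=un_{\lambda-1}=u^2\tau$. We rebuild a static dictionary
after each selection, alternating between two regions of $n_{\lambda-1}u^{O(1)}$ words.

For $\rho\ge1$ we use Corollary~\ref{cor:fast}. Let $\kappa$ be an integer constant such
that its insertion time is at most $\beta^{2^\kappa}$ and its space is at most
$\beta^{2^\kappa k^2}$. Choose
\begin{equation}\label{eq:beta}
\beta=n_{\max\{0,\mu-\kappa\}},\qquad k=\log n_\lambda/\log\beta .
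\end{equation}
Then $\beta^k=n_\lambda<N$, so $k\le W$. Also $2\le k\le2^{\rho+1+\kappa}$, so a look-up
takes $O(\rho)$ time. An insertion takes time at most
$n_\mu u^{2^\kappa}=\tau u^{O(1)}$. The space of each copy is at most
$n_\lambda^{2^\kappa k}\le n_{\lambda+\rho+1+2\kappa}$. This is at most $n_j$ if we take
$c=2\kappa+1$.
\end{proof}

We maintain all these dictionaries at all nodes of every live $Y_j$, from the time the
node is created. There are $O(rJ)\le u$ of them per node. This completes the data
structure, which meets the bounds on space and insertion time in
Proposition~\ref{prop:path}. It remains to describe the search.

\subsection{Binary search with tentative answers}\label{sec:runs}
A \emph{test} at depth $i$ is a look-up of $x_i$ in one of our dictionaries. If it
succeeds, it returns the node $x_i$. It may fail even though $x_i$ is a node. At depth
$d+1$ every test fails by convention. At any moment, one constant time test is designated
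as the \emph{cheap} test.

The search holds a \emph{current node} $v=x_a$ and a stack of depths larger than $a$, with
the smallest on top. Let $e$ be the top entry. We use two actions.

\begin{description}
\item[Step.] If $e=a+1$, look for $x_e$ among the children of $v$. If it is absent, then
$v$ is the answer. If it is present, move to it and pop $e$.

If $e>a+1$, apply the cheap test at depth $i=\lfloor(a+e)/2\rfloor$. If it succeeds, move
to $x_i$. If it fails, push $i$.
\item[Sweep.] A sweep has a list of tests, beginning with the cheap one. In a \emph{pass},
we apply them in order at the top entry $e$ until one succeeds. If one does, we move to
$x_e$, pop $e$, and make another pass. If all fail, the sweep ends.
\end{description}

A \emph{run} starts with only $d+1$ on the stack. It consists of steps, with sweeps
between some of them. Each run has a set of \emph{targets}, which is an initial segment of
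$x_0,\ldots,x_{i^*}$. The run stops when the answer is found, and at the latest when the
current node is not a target.

Call a stack entry $e$ \emph{false} if $x_e$ is a target. A \emph{detour} is a maximal
period during which the stack holds a false entry. It starts with a step in which the
cheap test fails at a target $x_e$. All entries pushed during the detour are smaller than
$e$, so they are false too. The detour ends when we move to $x_e$, unless the run stops
earlier. The \emph{length} of a detour is its number of steps, including the one that
starts it. All steps not counted in this way are \emph{regular}.

\begin{lemma}\label{lem:regular}
A run has $O(b)$ regular steps.
\end{lemma}
\begin{proof}
Let $e^*$ be the smallest entry that is not false. Popping it stops the run, so $e^*-a$
never increases while the run lasts. In a regular step $e^*$ is on top. The step either
stops the run, or reduces $e^*-a\ge2$ to at most $\lceil(e^*-a)/2\rceil$.
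\end{proof}

We will later use a different kind of step. For this reason we state the next bounds in
terms of an upper bound $R$ on the number of regular steps in a run. Note that every
successful pass pops an entry, so there are no more successful passes than steps.

\subsection{The first phase}

\begin{lemma}\label{lem:phase1}
Starting from the root, in $O(R+r\log r)$ time we find the answer, or reach a node of
level $0$, or reach a $j$-covered node of level at most $j+1$ for some $j$.
\end{lemma}
\begin{proof}
We use one run, together with a binary search for $j$. We keep integers $\lo<\hi$,
initially $-1$ and $r$. The invariant is that $\lev(v)\le\hi$, and that $v$ is
$\lo$-covered unless $\lo=-1$. Both properties pass to descendants. Write
$m=\lfloor(\lo+\hi)/2\rfloor$.

At the start and after every move, we \emph{narrow} the interval as follows. While
$\hi>\lo+1$, set $\hi=m$ if $\lev(v)\le m$, and otherwise set $\lo=m$ if $v$ is
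$m$-covered. If neither applies, continue the run. The run stops when $\hi=\lo+1$, and
then $v$ is as required. The interval shrinks $O(\log r)$ times.

The targets are the nodes on the query path that, for some $j<r$, have level above $j$
and are not $j$-covered. They form an initial segment. At a node that is not a target,
the narrowing continues until the run stops. By Lemma~\ref{lem:three}, every target is in
some $G_j$.

The cheap test is a look-up in $G_m$. After every $r$th step we sweep with the list
$G_m,G_0,\ldots,G_{r-1}$. Such a sweep pops all false entries, so a detour has length at
most $r$.

Suppose the cheap test fails at an existing node $z$. By Lemma~\ref{lem:three}, $z$ has
level at most $m$ or is $m$-covered. So the interval will have shrunk by the time we have
moved to $z$ and narrowed. Hence there are $O(\log r)$ detours, and the run has
$O(R+r\log r)$ steps. For the same reason, only $O(\log r)$ successful passes go beyond
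the cheap test, and these take $O(r)$ time each. Each sweep has at most one failing pass,
which takes $O(r)$ time, that is, constant time per step.
\end{proof}

\subsection{The second phase}\label{sec:phase2}
We are now at a $j$-covered node of level at most $j+1$, and $j$ stays fixed. All
descendants of this node have their true weights in $Y_j$. The aim is to reach level $0$.

A test of \emph{strength} $\rho$ is a look-up in $D(v,\lev(v),\rho)$, where $v$ is the
current node. The cheap test has strength $0$. Define the \emph{credit} as
\[
g=j-c-\lev(v).
\]
It starts at $-c-1$ or more, never decreases, and stays below $r$. By
Lemma~\ref{lem:local}, tests of strength $\rho\le g$ are available in $O(1+\rho)$ time.

In this phase all targets will have level at least $1$. If a detour starts at $v$ with the
push of $e$, we call $\delta=\lev(v)-\lev(x_e)$ its \emph{drop}. We use three facts about
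drops.
\begin{itemize}
\item[(i)] We have $\delta\ge1$, since the cheap test failed.
\item[(ii)] The drops of all detours in the phase sum to at most $r$. Indeed, each detour
except possibly the last is completed, and it then lowers the level by its drop.
\item[(iii)] A sweep that includes a test of strength at least $\delta$ ends the detour.
Indeed, all false entries refer to nodes between $v$ and $x_e$.
\end{itemize}

Let $L$ be the least power of two with $L\ge J$. For $0\le i\le J$, the \emph{fast sweep of
order $i$} uses strength $0$, followed by those of the strengths $1,2,4,\ldots,2^i$ that
are at most $g$. We perform it after every $2^iL$ steps of a run. The periods of the
sweeps are powers of two. So in a precomputed list sorted by period, the sweeps due after
a step form a prefix, and finding them causes no extra cost.

\begin{lemma}\label{lem:fast-sweeps}
The fast sweeps take constant time per step, plus $O(r)$ time for the whole phase. A
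detour with drop $\delta$ that starts with credit $g\ge2\delta$ has length at most
$2\delta L$.
\end{lemma}
\begin{proof}
A failing pass of order $i$ takes $O(2^i)$ time. The cost per step is therefore
$O(\sum_{i=0}^J2^i/(2^iL))=O(1)$.

Consider a successful pass that lowers the level by $\delta'$ without reaching level $0$.
The tests that failed in it have strength less than $\delta'$, so the pass takes
$O(1+\delta')$ time. A pass that reaches level $0$ takes $O(r)$ time and ends the phase.
This proves the first claim.

For the second claim, let $i$ be least with $2^i\ge\delta$. Then $i\le J$ and
$2^i<2\delta\le g$. By (iii), the next fast sweep of order $i$ ends the detour.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:path}]
After the first phase we make a sequence of runs with fast sweeps. Suppose a run starts at
level $\lambda\geq 1$ with credit $g$, and put $\gamma=\max\{0,\lfloor g/2\rfloor\}$. Its
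targets are the nodes on the query path of level at least $\max\{1,\lambda-\gamma\}$.

Every detour in this run has drop at most $\gamma$, so the length bound of
Lemma~\ref{lem:fast-sweeps} applies to it. The run finds the answer, or reaches level $0$,
or raises the credit by at least $\gamma+1$. Hence there are $O(\log r)$ runs.

By (ii), the detours have total length at most $2rL$. So the second phase takes
$O((R+r)\log r)$ time. By Lemma~\ref{lem:regular} we have $R=O(b)$, and from level $0$ we
finish in $O(b)$ time.
\end{proof}

\textbf{Path search is thereby solved}, and we can feed the solution back into
Lemma~\ref{lem:signatures}.

\begin{corollary}[lean dictionary]\label{cor:lean}
With $\beta,k,N$ as in Lemma~\ref{lem:signatures}, there is a dictionary with look-up time
$O(\log k\log\log k)$, insertion time $\beta^{O(1)}$ and space $N\beta^{O(1)}$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:path} with $u=\beta^3$. The tree has depth at most $4k^2$ and
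receives at most $\beta^{k+2}$ paths, so both $b$ and $r$ are $O(\log k)$.
\end{proof}

\section{Long keys}\label{sec:long}
We now prove Theorem~\ref{thm:incremental}. Two improvements are needed. We reduce the
number of runs to a constant, and we reduce the number of regular steps in a run.

\subsection{A constant number of runs}
We add a second family of local dictionaries to the structure of Section~\ref{sec:path}.
They are based on Corollary~\ref{cor:lean}, which itself uses only the unmodified
structure, so there is no circularity.

\begin{lemma}\label{lem:lean-local}
For $\lambda\le j$ and every $\rho\in\{1,2,4,\ldots,2^J\}$, we can maintain
$D(v,\lambda,\rho)$ with look-up time $O(\rho\log\rho)$, within the other bounds of
Lemma~\ref{lem:local}.
\end{lemma}
\begin{proof}
Repeat the proof of Lemma~\ref{lem:local} with the lean dictionary. Choose $\kappa$ so that
$\beta^{2^\kappa}$ bounds its insertion time and its space per unit of capacity. With the
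parameters (\ref{eq:beta}), we have $\log k=O(\rho)$ and
$\beta^{2^\kappa}\le\tau u^{O(1)}$. The capacity is $n_\lambda/\tau$, so the space is
$n_\lambda u^{O(1)}\le n_ju^{O(1)}$.
\end{proof}

\begin{lemma}\label{lem:phase2}
With these dictionaries, the second phase takes $O(R+r\log r)$ time.
\end{lemma}
\begin{proof}
We begin with at most $c+1$ runs as in the proof of Proposition~\ref{prop:path}, until
$g\ge0$. The level is then at most $j$. After that we make a single run, whose targets are
all nodes on the query path of level at least $1$.

In this run we use lean sweeps in addition to the fast ones. For $0\le i\le J$, the
\emph{lean sweep of order $i$} uses strength $0$, followed by the strengths
$1,2,4,\ldots,2^i$ from Lemma~\ref{lem:lean-local}. We perform it after every $\pi_i$
steps, where $\pi_i$ is the least power of two with
\[
\pi_i\ge2^i(i+1)(J-i+1)^2 .
\]
A failing pass of order $i$ takes $O(2^i(i+1))$ time. The cost per step is therefore
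$O(\sum_i(J-i+1)^{-2})=O(1)$. As in Lemma~\ref{lem:fast-sweeps}, the successful passes take
constant time per step, plus $O(r\log r)$ in total.

It remains to bound the detours. Those that start with $g\ge2\delta$ have total length at
most $2rL$, by Lemma~\ref{lem:fast-sweeps}. Consider a detour that starts with
$g<2\delta$, and let $i$ be least with $2^i\ge\delta$. By (iii), its length is at most
$\pi_i$. It starts with $0\le g<2^{i+1}$, and its completion raises $g$ by
$\delta>2^{i-1}$. So there are at most four such detours for each $i$. Their total length is
at most
\[
4\sum_{i=0}^J\pi_i=O\Bigl(J2^J\sum_{s\ge0}(s+1)^22^{-s}\Bigr)=O(r\log r).\qedhere
\]
\end{proof}

\subsection{Multiway steps}\label{sec:multiway}
From here on, the named tree is the trie of the keys. A character has
$\lceil\log_2W\rceil$ bits, the depth is $d=\lceil\ell/\lceil\log_2W\rceil\rceil$, and a
node is named by its depth and its prefix. Let $u$ be the least power of two with
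$u\ge W^5$. We return to the parameters $b$ and $r$ of the introduction, with $N$ in place
of $n$. Then $\log d=O(b)$, and there are $O(r)$ levels. Put
\[
h=1+\lceil\sqrt{b/r}\,\rceil .
\]
Since $h=O(\sqrt{\log W})$, we have $h^{O(h)}=W^{O(1)}$.

The next lemma is the parallel hashing of Beame and Fich \cite{BF02}. We include a proof
in the form that we need.

\begin{lemma}\label{lem:parallel}
Let $X$ be a set of $q\ge1$ strings, each made of $h$ chunks of $f$ bits, where $hf=O(W)$.
In $(qh)^{O(h)}W^{O(1)}$ time and space we can build a table with the following property.
Given a string $x$, it returns in constant time a member of $X$ that shares the most
leading chunks with $x$, together with the number of chunks shared.
\end{lemma}
\begin{proof}
By (K3), there is a multiplier $\alpha$ that hashes the distinct chunks occurring in $X$
injectively to $s=O(\log(qh))$ bits. If $f\le s$, use the identity instead. Let $F(x)$ be
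$x$ with each chunk replaced by its hash value, padded with zeros. To compute $F(x)$ in
constant time, isolate the even-numbered chunks, multiply by $\alpha$ and mask. The
products do not overlap. Then do the same for the odd-numbered chunks.

There are at most $2^{hs}=(qh)^{O(h)}$ possible patterns $F(x)$. For each of them, store in
a static dictionary a string $z\in X$ for which $F(z)$ shares the most leading chunks with
the pattern.

Suppose that $z'\in X$ shares $k$ leading chunks with $x$. Then $F(z)$ shares at least $k$
leading chunks with $F(x)$, and hence with $F(z')$. By injectivity, $z$ shares $k$ leading
chunks with $z'$, and hence with $x$. So $z$ is a correct answer. The number of shared
chunks is obtained from the most significant bit in which $x$ and $z$ differ.
\end{proof}

Let $\eta=1/(Ch)$ for a large constant $C$. Consider a node $v$ of depth $a$ and an integer
$s\le\lceil\log N\rceil$. As long as $|v|\le2^s$, we run Lemma~\ref{lem:select} at $v$ with
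$\tau=2^{\lceil(1-\eta)s\rceil}$. The \emph{sample} $X(v,s)$ contains one key below each
selected node, so it has at most $2^{\eta s}$ keys.

For each $e$ with $a+1<e\le d+1$, put $\Delta=\lceil(e-a)/h\rceil$. From each sample key,
take the $h$ chunks of $\Delta$ characters that follow depth $a$, padded with zeros where
necessary. Build the table of Lemma~\ref{lem:parallel} for these strings. For $C$ large
enough, all these tables together take time
\[
2^{O(\eta sh)}W^{O(1)}\le2^{s/2}W^{O(1)}\le\tau W^{O(1)} .
\]
So we can rebuild them in the background after each selection, in fresh memory. This takes
$W^{O(1)}$ time and space per insertion. Every descendant of weight at least $u\tau$ then
has a key in the sample that is in service.

Call a node \emph{small} if its weight is less than $(4u)^{2/\eta}=W^{O(h)}$. The search
will be finished by other means as soon as the current node is small. If $v$ is not small,
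we use the value of $s$ with $2^{s-1}<|v|\le2^s$. Then
\begin{equation}\label{eq:thin}
u\tau\le4u|v|^{1-\eta}\le|v|^{1-\eta/2}.
\end{equation}
In particular, the sample is not empty. We replace the case $e>a+1$ of a step by the
following constant time action.

\begin{description}
\item[Multiway step.] Use the table to find the largest $k$ such that $a+k\Delta<e$ and the
query key shares its first $a+k\Delta$ characters with a key of the sample. Move to
$x_{a+k\Delta}$, using the ancestor array of the leaf of that key.

Let $i=a+(k+1)\Delta$. If $i<e$, apply the cheap test at depth $i$. If it succeeds, move to
$x_i$. If it fails, push $i$.
\end{description}

As before, an entry is pushed only after a failed cheap test from the current node. So the
analysis of detours and sweeps is unchanged.

\begin{lemma}\label{lem:multiway}
With multiway steps, $R=O(b/\log h+hr)$.
\end{lemma}
\begin{proof}
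Suppose that the cheap test of a multiway step succeeds. By the choice of $k$, the node
$x_i$ has no sample key below it. By (\ref{eq:thin}), the step reduces the weight from $|v|$
to less than $|v|^{1-\eta/2}$. The logarithm of the weight is at most $\log N$ at the root,
and is at least $\log u$ until we reach a small node. So this happens $O(r/\eta)=O(hr)$
times.

Every other regular step either stops the run, or reduces the quantity $e^*-a\ge2$ from
Lemma~\ref{lem:regular} to at most $\lceil(e^*-a)/h\rceil$. There are $O(1+b/\log h)$ such
steps.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:incremental}}
We keep the keys in a sorted list. Each trie node stores the smallest and the largest key
below it. It also has two B-trees as in (K1), one over the keys below it and one over the
characters of its children. All of this takes $W^{O(1)}$ time and space per insertion.

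To search for $x$, we run the two phases with multiway steps. They end in one of two ways.
\begin{itemize}
\item We reach a small node $v$. This includes every node of level $0$. We search for $x$
among the keys below $v$, in $O(h)$ time.
\item We find that $v$ is the deepest node on the path of $x$. In constant time we find the
last child of $v$ whose character is smaller than the next character of $x$, and we return
the largest key below that child.
\end{itemize}
In either case, if no key below $v$ is at most $x$, then the answer is the list predecessor
of the smallest key below $v$.

By Lemmas~\ref{lem:phase1}, \ref{lem:phase2} and~\ref{lem:multiway}, the search takes
$O(b/\log h+hr+r\log r)$ time. We have $\log h=\Theta(\log(b/r))$ and
$hr=O(r+\sqrt{br})=O(r+b/\log(b/r))$. Since $u=W^{O(1)}$, insertions take $W^{O(1)}$ time
and the space is $NW^{O(1)}$. \textbf{Theorem~\ref{thm:incremental} is proved.}

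\section{Fast updates in linear space}\label{sec:reduction}
It remains to prove Theorem~\ref{thm:reduction}. We first describe a structure that is set
up empty in $O(N)$ time, survives $N$ updates, and uses $O(N)$ space. As in \cite{Wil83},
we group the keys into buckets and use the slow structure only for the bucket boundaries.

Choose $P=W^{O(1)}$ with $P\ge W^3$, so that $P$ bounds the insertion time of the given
structure, as well as its space and set-up time per unit of capacity. If $N\le P^2$, a
dynamic fusion tree solves the problem in constant time. So assume $N>P^2$.

\subsection{Buckets}
The universe is divided into intervals called \emph{buckets}. The keys of each bucket are
kept in a dynamic fusion tree. The left endpoint of a bucket is its \emph{splitter}.
Initially there is one bucket, with splitter $0$. Buckets are never removed, and there will
be at most $N/P+1$ of them. The splitters are stored in two copies of the given structure,
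which take $O(N)$ space.

The buckets have increasing labels from a range of size $O(N/P)$, by (K4), and an array maps
labels to buckets. The labels of the nonempty buckets are kept in a van Emde Boas tree (K5).

To search for $x$, we find its bucket through the splitters and search its fusion tree. If
this gives no key, we return the largest key of the preceding nonempty bucket. An update
finds the bucket in the same way and updates its fusion tree. It also updates the van Emde
Boas tree if the bucket becomes empty or nonempty.

We divide the updates into rounds of $P$. At the start of a round we look at a largest
bucket $A$. If it has more than $4P$ keys, we do the following in the background during the
round.
\begin{enumerate}
\item Create a bucket $A'$ immediately after $A$, with an empty interval. Compute the label
changes on a private copy. Apply the decreases from left to right, and then the increases
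from right to left, so that the labels remain in order throughout. Then give $A'$ its label.
\item Repeat $3P$ times: move the largest key of $A$ to $A'$, and make it the splitter of
$A'$.
\item Insert the final splitter of $A'$ into the given structure.
\end{enumerate}
Until the round ends, an operation directed to $A$ is also compared with the current splitter
of $A'$. Bucket $A$ loses at most $4P$ keys in the round, so a moved key is always larger than
the splitter of $A$.

Apply Lemma~\ref{lem:counters} with $q=P$ to the bucket sizes at the ends of the rounds. It
shows that every bucket has $O(P\log N)=W^{O(1)}$ keys. So all fusion tree operations take
constant time.

A bucket size changes by one at a time. Hence we can keep the buckets grouped by size in a
doubly-linked list, and have a largest one available, in constant time per change. The
background work amounts to a constant number of instructions, fusion tree operations and van
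Emde Boas operations per update. Each operation therefore takes
$O(Q(N/P+1)+\log(\log N/\log W))$ time.

\subsection{Space and rebuilding}
Each fusion tree runs in a virtual memory of $O(P\log N)$ words. This is divided into pages of
$P$ words, which are allocated on first use through a table of $O(\log N)$ entries. A bucket
whose size never exceeds $m$ uses $O(1+m/P)$ pages. There are at most $N$ insertions and $3N$
moves, so the peak sizes of all buckets sum to at most $4N$. Hence the space is $O(N)$.

Finally we remove the limit on the number of updates by global rebuilding \cite{Ove83}. A period
that starts with $n$ keys lasts for $\lceil n/4\rceil$ updates. In its first half we set up a
new structure with $N=4n$. In its second half we copy the keys to the new structure in
increasing order, a constant number per update, using a sorted linked list. Updates to the range
already copied are applied to both structures. The new structure serves during the next period,
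and it receives fewer than $N$ updates in all. Sets of constant size are handled directly.

At any time two structures exist, one at the even addresses and one at the odd addresses. Both
have $N=\Theta(n)$, so the space is $O(n)$ and $N/P+1\le n$. \textbf{This proves
Theorem~\ref{thm:reduction}.}

At each rebuilding we may choose a single dynamic fusion tree instead, if its bound is smaller.
Together with Theorem~\ref{thm:incremental}, \textbf{this proves Corollary~\ref{cor:main}.}

\section{An open problem}\label{sec:open}
Can the term $r\log r$ in Corollary~\ref{cor:main} be replaced by $r$? This would match
Theorem~\ref{thm:PT} for all parameters, and would show that randomization does not help in
dynamic predecessor search. In our second phase, the extra factor arises because there are about
$\log r$ orders of sweeps and each needs its share of the time. We do not know whether it is
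inherent.

The basic case is $U=n^2$ with $W=\Theta(\log n)$. There the deterministic complexity of ordered
sets now lies between $\Omega(\log\log n)$ and $O(\log\log n\cdot\log\log\log n)$. For
dictionaries it lies between the $\Omega(\log\log\log n)$ of \cite{YZ26} and the same upper
bound.

\end{document}
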